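# A proof of the Dolgachev–Reider conjecture on smooth congruences of lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the universal bundles of the Grassmannian of lines in $\mathbb P^3$ are semistable on every smooth nondegenerate surface in it, as conjectured by Dolgachev and Reider. We also determine exactly when they fail to be stable. It follows that the bidegree $(a,b)$ of such a surface satisfies the sharp bounds $a\le 3b$ and $b\le 3a$.

## 1. Introduction

We work over $\mathbb C$. Let $V$ be a four-dimensional vector space and $\mathbb P^3$ its space of one-dimensional subspaces. The Grassmannian $G$ of lines in $\mathbb P^3$ is a smooth quadric in $\mathbb P^5$. A *smooth congruence* is a smooth irreducible projective surface $S\subset G$. It is *nondegenerate* if it lies in no hyperplane of $\mathbb P^5$.

Write $H$ and $K$ for the hyperplane and canonical classes of $S$, and $\ell_t\subset\mathbb P^3$ for the line corresponding to $t\in S$. Let
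$$0\to\mathcal U\to V\otimes\mathcal O_S\to\mathcal Q\to0$$
be the restriction of the universal sequence. The *order* $a=c_2(\mathcal Q)$ counts the lines of $S$ through a general point. The *class* $b=c_2(\mathcal U)$ counts those in a general plane. The pair $(a,b)$ is the *bidegree*, and $d=H^2=a+b$. Stability always means slope stability with respect to $H$.

It is a classical problem to determine which bidegrees occur. Dolgachev and Reider [DR] conjectured that the universal bundles are semistable on every nondegenerate smooth congruence. By Bogomolov's inequality, this would imply $a\le3b$ and $b\le 3a$.

**Previous results.** To my knowledge, the best general bound on the bidegree is $a=O(b^{4/3})$, due to Gross [Gr], and no linear bound was known. Arrondo and Cobo [AC] proved the conjecture for $d\le10$.

We prove the conjecture in all degrees, in a stronger form. A *scroll* is a $\mathbb P^1$-bundle over a curve whose fibres are lines in $\mathbb P^5$.

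**Theorem.** *Let $S$ be a nondegenerate smooth congruence. Then $\mathcal U$ and $\mathcal Q$ are semistable. Moreover, $\mathcal U$ fails to be stable if and only if $S$ is one of the following:*

1. *a rational scroll of bidegree $(2,2)$;*
2. *an elliptic scroll of bidegree $(3,3)$;*
3. *a Veronese surface of bidegree $(3,1)$.*

*The same statement holds for $\mathcal Q$, with $(1,3)$ in place of $(3,1)$.*

**Corollary.** *Every nondegenerate smooth congruence satisfies $a\le3b$ and $b\le3a$. Every irreducible homogeneous vector bundle on $G$ has semistable restriction to it.*

The Veronese surfaces of bidegrees $(3,1)$ and $(1,3)$ show that the constant $3$ is optimal.

**Method.** De Cataldo [dC] studies codimension two submanifolds of quadrics of dimension at least five. He evaluates the double point formula on distinguished subvarieties, such as fibres and exceptional divisors, and compares the outcome with positivity and genus bounds. We follow this strategy, but our subvarieties lie in a blow-up of $S\times S$.

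A destabilizing subsheaf of $\mathcal U$ marks a point on the general line of $S$. We form an effective $2$-cycle $\Xi$ from the pairs of lines whose marked points are collinear with a fixed general point. The smoothness of $S$ gives a Chern class $\Omega$ that vanishes on the components where the two marked points coincide. We bound $\Omega$ from below on the other components, and the double point formula computes $\Omega\cdot\Xi$. The result is then compared with Castelnuovo's bound. The blow-up of the diagonal is used as in the standard theory of double points [Fu, §9.3].

## 2. Preliminaries

### Two classical facts

The self-intersection of $S$ in $G$ is $a^2+b^2$, and $c(T_G)=1+4H+7H^2+\cdots$. This gives the double point formula (cf. [AS]):
$$a^2+b^2=c_2(N_{S/G})=7d+4HK+K^2-c_2(S).\tag{1}$$

An irreducible curve of degree $m$ and geometric genus $g$ in $\mathbb P^3$ satisfies $2g-2\le m(m-3)$, with equality only for smooth plane curves. If it is not planar, Castelnuovo's bound $g\le\lfloor (m-2)^2/4\rfloor$ holds [ACGH, Ch. III, §2]. Equivalently,
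$$2g-2\le m(m-3)-2\left\lfloor (m-1)^2/4\right\rfloor.\tag{2}$$

### A destabilizing section

Projective duality identifies $G$ with the Grassmannian of lines in the dual space. It exchanges $\mathcal U$ with $\mathcal Q^*$ and $a$ with $b$, and it preserves nondegeneracy. It therefore suffices to treat $\mathcal U$.

Assume that $S$ is nondegenerate and that $\mathcal U$ is not stable. Then there is a saturated invertible subsheaf $\mathcal O(-M)\subset\mathcal U$ with $MH\le d/2$. Put
$$L=H-M,\qquad m=MH,\qquad l=LH,$$
so that
$$l+m=d,\qquad l\ge m.$$
We will prove that $l=m$ and that $S$ is on the list of the Theorem.

The inclusion is a section $\varphi\in H^0(\mathcal U(M))$ with finite zero scheme $Z$. Choose a sequence of point blow-ups $\rho:\widetilde S\to S$, with centres over $Z$, such that $I_Z\mathcal O_{\widetilde S}=\mathcal O(-D)$ is invertible. We omit $\rho^*$ from divisor classes.

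Put $P=M-D$. Then $\mathcal O(-P)$ is a subbundle of $\rho^*\mathcal U$. It defines a morphism
$$f:\widetilde S\to\mathbb P^3,\qquad f^*\mathcal O(1)=\mathcal O(P),\qquad f(x)\in\ell_{\rho(x)}.$$
Both $P$ and $M$ are nef, the latter because it has finite base locus.

Let $\Sigma=f(\widetilde S)$ and $n=P^2\ge0$. We have $PH=m$ and $PM=M^2$. Since $c_2(\rho^*\mathcal U(P))=b-m+n$ vanishes,
$$b=m-n,\qquad a=l+n,\qquad (H-P)^2=a-m,\qquad \operatorname{length}Z=c_2(\mathcal U(M))=M^2-n.\tag{3}$$

## 3. The case $n=0$

Here all the lines meet a fixed curve. Smooth congruences with a fundamental curve were classified by Arrondo and Gross [AG]. We give a direct proof of what we need.

**Proposition 1.** *If $n=0$, then $l=m$, and $S$ is a rational scroll of bidegree $(2,2)$ or an elliptic scroll of bidegree $(3,3)$.*

*Proof.* The image $\Sigma$ is a point or a curve, and every line of $S$ meets it. The lines meeting a fixed line form a hyperplane section of $G$. By nondegeneracy, $\Sigma$ is therefore a curve of degree $k\ge2$.

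If $Z\neq\emptyset$, then $PD=-D^2>0$. Some exceptional curve over a point $t\in Z$ would then map onto $\ell_t$, forcing $\Sigma=\ell_t$. So $Z=\emptyset$, and $f$ lifts to a morphism from $S$ to the normalization $B$ of $\Sigma$. Put $\kappa=2g(B)-2$.

The surface $S$ embeds as a divisor in the $\mathbb P^2$-bundle
$$X=\{(x,\ell)\in B\times G:\ \ell\text{ passes through the image of }x\}.$$
This is the bundle of one-dimensional subspaces of $\mathcal O_B(-1)\otimes\big((V\otimes\mathcal O_B)/\mathcal O_B(-1)\big)$, which has degree $-2k$. Its tautological line bundle is $\mathcal O(-H)$. If $F$ is a fibre, then $H^3=2k$ and $H^2F=1$. Up to codimension two, the relative Euler sequence gives
$$c(T_X)=1+\big(3H-(2k+\kappa)F\big)+\big(3H^2-(4k+3\kappa)HF\big),$$
and hence
$$c(T_G)/c(T_X)=1+\big(H+(2k+\kappa)F\big)+\big(H^2+\kappa HF\big).$$

Write $S\equiv rH+jF$, where $r\ge1$. Then $b=m=kr$ and $a=l=kr+j$, so $j=l-m\geq 0$. The total Chern class of $N_{S/G}$ is the restriction to $S$ of $(1+S)\,c(T_G)/c(T_X)$. Thus (1) reads
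$$(kr+j)^2+(kr)^2=(2kr+j+\kappa r)+(4kr^2+2rj+\kappa r^2).$$
Rearranging,
$$r(r+1)\big(\kappa-k(k-3)\big)=r(r-1)k(k-1)+2rj(k-1)+j(j-1).$$
The left side is nonpositive, and each term on the right is nonnegative. Therefore $j=0$, $r=1$, and $\Sigma$ is a smooth plane curve. So $l=m$, and $S$ is a scroll of bidegree $(k,k)$ over $\Sigma$.

It remains to exclude $k\ge4$. Let $\Lambda$ be the plane of $\Sigma$. Its equation vanishes on $\mathcal O(-M)$, so it gives a section of $(\mathcal U/\mathcal O(-M))^*=\mathcal O(L)$. This section vanishes exactly at the lines contained in $\Lambda$, and it is nonzero by nondegeneracy. As $L$ has degree one on the rulings, the zero divisor contains a section $B'$ of the scroll.

Thus $B'$ is a smooth curve in the dual plane $\Lambda^*$, and there is an isomorphism $\Sigma\to B'$ sending each point to a line through it. An isomorphism between smooth plane curves of degree at least four is linear [ACGH, App. A, Exercise 18]. So it is given by an invertible $3\times3$ matrix $A$ with $x^{\mathsf T}Ax=0$ on $\Sigma$. Since $\Sigma$ lies on no conic, $A$ is skew-symmetric. It is then singular, a contradiction. ∎

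## 4. The main inequality

In this section $n>0$, so $\Sigma$ is a surface and $f$ is generically finite.

**Proposition 2.** *We have*
$$L(L+K)\ge l(l-3)-2b(n-1).$$
*If $\Sigma$ is a plane, then $L(L+K)\ge l(l-3)$.*

### 4.1. The blown-up product

Let $\Delta\subset\widetilde S\times S$ be the graph of $\rho$. Let $W$ be the blow-up of $\widetilde S\times S$ along $\Delta$, with exceptional divisor $E$ and projections $\pi_1:W\to\widetilde S$ and $\pi_2:W\to S$. It is a smooth fourfold. Points of $E$ are pairs $(x,[v])$ with $0\ne v\in T_{\rho(x)}S$.

Subscripts $1,2$ denote pullbacks from the two factors, and $\mathrm{pt}_i$ is the pullback of the class of a point. On $W$, the symbol $P$ always means $\pi_1^*P$. We compute modulo numerical equivalence. Note that $EH_1=EH_2$ and $EM_1=EM_2$.

The normal bundle of $\Delta$ is $\rho^*T_S$. For classes $\eta_i$ of codimension $i$ pulled back from $\widetilde S\times S$, the usual blow-up formulas give
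$$E\eta_3=0,\qquad E^2\eta_2=-\deg(\eta_2|_\Delta),\qquad E^3\eta_1=K\cdot\eta_1|_\Delta,\qquad E^4=c_2(S)-K^2.\tag{4}$$

Because $S$ is embedded, $\Delta$ is the scheme-theoretic preimage of the diagonals of both $\mathbb P^5\times\mathbb P^5$ and $G\times G$. The first diagonal is cut out by forms of bidegree $(1,1)$. Hence
$$H_1+H_2-E\ \text{ is nef.}\tag{5}$$
The second is the zero scheme of the natural map $\mathcal U_1\to\mathcal Q_2$. On $W$ we therefore obtain a **nowhere zero** homomorphism
$$\beta:\mathcal U_1\to\mathcal Q_2(-E).$$
At $(x,[v])\in E$, with $t=\rho(x)$, it is a nonzero multiple of $v\in T_tS\subset\operatorname{Hom}(\mathcal U_t,\mathcal Q_t)$.

Let $\mathcal T=(V\otimes\mathcal O_W)/\mathcal O(-P)$, a bundle of rank three. Since $\mathcal U_1|_E=\mathcal U_2|_E$, the natural map $\mathcal U_2\to\mathcal T|_E$ has image
$$(\mathcal U_1/\mathcal O(-P))|_E=\mathcal O_E(P-H_1).$$
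Its kernel $\mathcal F$ is locally free of rank two:
$$0\to\mathcal F\to\mathcal U_2\to\mathcal O_E(P-H_1)\to0.\tag{6}$$
By construction, $\mathcal U_2\to\mathcal T$ restricts to a homomorphism
$$\alpha:\mathcal F\to\mathcal T(-E).$$

**Lemma 3.** *At any point of $W$, the map $\alpha$ is injective on the fibre if and only if $\beta$ is nonzero on the fibre of $\mathcal O(-P)\subset\mathcal U_1$.*

*Proof.* At a point $(x,t)$ outside $E$, both conditions say that $f(x)\notin\ell_t$.

Near a point of $E$, let $\varepsilon$ be an equation of $E$ and let $p$ generate $\mathcal O(-P)$. Write $p=u+\varepsilon y$, with $u$ a section of $\mathcal U_2$ and $y$ a section of $V\otimes\mathcal O_W$. Complete $u$ to a frame $u,u'$ of $\mathcal U_2$. Then $u,\varepsilon u'$ is a frame of $\mathcal F$. Trivializing $\mathcal O(-E)$ by $\varepsilon$, we have
$$\alpha(u)=-y\bmod p,\qquad\alpha(\varepsilon u')=u'\bmod p,\qquad\beta(p)=y\bmod\mathcal U_2.$$
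On $E$ we have $p=u$, so both conditions say that $u,u',y$ are linearly independent. ∎

The section $\pi_2^*\varphi$ takes values in $\mathcal O(-P)\otimes\mathcal O(M_2)$ along $E$. It therefore defines sections
$$\sigma\in H^0(\mathcal F(M_2)),\qquad\tau=\alpha(\sigma)\in H^0(\mathcal T(M_2-E)).$$
The zero scheme $Z(\sigma)$ is supported in $\pi_2^{-1}(Z)$.

On $W^\circ=W\setminus Z(\tau)$, the value of $\tau$ at $w$ determines a line $\lambda(w)\subset\mathbb P^3$ through $f(\pi_1(w))$. For general $w=(x,t)$, this is the line joining $f(x)$ and $f(t)$. Here and below we identify $S\setminus Z$ with its preimage in $\widetilde S$.

### 4.2. An effective cycle

The irreducible components of $\pi_2^{-1}(Z)$ are finitely many surfaces. For each $t\in Z$ they are:

- the strict transform of $\widetilde S\times\{t\}$;
- the surfaces $\gamma\times\mathbb P(T_tS)\subset E$, where $\gamma$ is an irreducible curve in $\rho^{-1}(t)$.

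Call a surface of the second kind *negligible* if $f$ contracts $\gamma$.

The map $\alpha$ is injective at a general point of every component that is not negligible. For the strict transforms, this holds because $\Sigma\not\subset\ell_t$. For the others, $f(\gamma)=\ell_t$, whereas a nonzero $v\in\operatorname{Hom}(\mathcal U_t,\mathcal Q_t)$ kills at most one point of $\ell_t$. So Lemma 3 applies.

Let $\mathcal C\subset\widetilde S$ be the union of the finitely many curves contracted by $f$ or by $\rho$. Put
$$W_0=E\cup\pi_1^{-1}(\mathcal C)\cup\pi_2^{-1}(\rho(\mathcal C)),$$
a closed set of dimension three.

A point $o\in\mathbb P^3\setminus\Sigma$ gives an exact sequence of vector bundles
$$0\to\mathcal O_W\to\mathcal T\to\overline{\mathcal T}\to0.$$
Composing $f$ with projection from $o$ gives a morphism $\bar f:\widetilde S\to\mathbb P^2$ with $\bar f^*\mathcal O(1)=\mathcal O(P)$. It is quasi-finite outside $\mathcal C$. Let $\bar\tau$ be the image of $\tau$ in $\overline{\mathcal T}(M_2-E)$, and let $\Theta$ be its zero scheme. As a set,
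$$\Theta\cap W^\circ=\{w\in W^\circ: o\in\lambda(w)\}.\tag{7}$$

We choose $o$ general, so that the following hold.

**(G1)** The composite $\mathcal F\to\overline{\mathcal T}(-E)$ is an isomorphism at a general point of each non-negligible component of $\pi_2^{-1}(Z)$.

**(G2)** $\dim(\Theta\cap W^\circ\cap W_0)\le1$.

For (G1), pick on each such component a point where $\alpha$ is injective. The image of $\alpha$ there determines a plane, and it suffices that $o$ avoid these finitely many planes. For (G2), the set of pairs $(w,o)$ with $w\in W^\circ\cap W_0$ and $o\in\lambda(w)$ has dimension at most four. Its general fibre over $\mathbb P^3$ therefore has dimension at most one.

**Lemma 4.** *Each of $\Theta$ and $Z(\sigma)$ is empty or of pure dimension two. The cycle $\Xi=[\Theta]-[Z(\sigma)]$ is effective, and*
$$\Xi\equiv P^2+PM_2+n\,\mathrm{pt}_2-E(2P+M_1)+E^2.\tag{8}$$
*In particular, $\mathrm{pt}_1\cdot\Xi=n-1$.*

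*Proof.* Outside $E\cup\pi_2^{-1}(Z)$, the set $\Theta$ lies in $\widetilde S\times_{\mathbb P^2}\widetilde S$. This has dimension two, because $\bar f$ has only finitely many positive-dimensional fibres. The set $\pi_2^{-1}(Z)$ has dimension at most two.

At a point $(x,[v])\in E$ with $\rho(x)\notin Z$, the section $\bar\tau$ vanishes exactly when $d\bar f(v)=0$. Since $\bar f$ is generically étale, $\Theta$ does not contain the irreducible threefold $E$. Hence $\dim\Theta\le2$.

Now $Z(\sigma)$ is a closed subscheme of $\Theta$, and both are zero schemes of sections of rank two bundles on a smooth fourfold. So both are empty or of pure dimension two, their cycles represent the second Chern classes, and $\Xi$ is effective.

Since $c(\overline{\mathcal T})=1+P+P^2$,
$$[\Theta]\equiv P^2+P(M_2-E)+(M_2-E)^2.$$
Put $\theta=P-H_1+M_2$. Twisting (6) by $M_2$ gives
$$c(\mathcal F(M_2))=c(\mathcal U_2(M_2))\,\frac{1+\theta-E}{1+\theta}.$$
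Together with (3), this yields
$$[Z(\sigma)]\equiv(M^2-n)\,\mathrm{pt}_2+E(P-M_1).$$
Subtracting gives (8). The last assertion follows from (4). ∎

### 4.3. Applying the double point formula

Define
$$\Omega=c_2\big(\mathcal Q_2(H_1-P-E)\big).$$
Expanding,
$$\Omega\equiv a\,\mathrm{pt}_2+H_2(H_1-P)+(H_1-P)^2-E(3H_1-2P)+E^2.\tag{9}$$

**Lemma 5.** $\ \Omega\cdot\Xi=L(L+K)-l(l-3)$.

*Proof.* Write (9) and (8) as
$$\Omega\equiv\omega_2-E\omega_1+E^2,\qquad \Xi\equiv\xi_2-E\xi_1+E^2,$$
where $\omega_1=3H_1-2P$, $\xi_1=2P+M_1$, and $\omega_2,\xi_2$ collect the terms without $E$. By (4),
$$\Omega\cdot\Xi=\omega_2\xi_2-\deg(\omega_2+\xi_2+\omega_1\xi_1)|_\Delta-K(3H+M)+c_2(S)-K^2.$$
Using (3), we find
$$\omega_2\xi_2=an+bm+(a-m)n=a^2+b^2-l^2$$
and
$$\begin{aligned}\deg(\omega_2+\xi_2+\omega_1\xi_1)|_\Delta&=(2a+l-m)+(2n+M^2)+(9m-4n-2M^2)\\&=3l+8m-M^2.\end{aligned}$$
The double point formula (1) gives
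$$c_2(S)-K^2=7(l+m)+4HK-a^2-b^2.$$
Combining these,
$$\Omega\cdot\Xi=-l^2+4l-m+M^2+LK.$$
The lemma follows because $L^2=l-m+M^2$. ∎

### 4.4. The components of $\Xi$

Let $Y$ be an irreducible surface appearing in $\Xi$ with positive coefficient. Put $e_Y=\mathrm{pt}_1\cdot Y\ge0$.

**Lemma 6.** *If $Y\subset Z(\tau)$, then $\Omega\cdot Y=0$.*

*Proof.* Suppose first that $Y\subset\pi_2^{-1}(Z)$. If $Y$ were not negligible, (G1) would show that the schemes $\Theta$ and $Z(\sigma)$ agree at its generic point. Its coefficient in $\Xi$ would then be zero. So $Y=\gamma\times\mathbb P^1$ is negligible. The classes $H_1,H_2,P,\mathrm{pt}_2$ vanish on $Y$, and $E|_Y$ is pulled back from $\mathbb P^1$. Thus $\Omega\cdot Y=0$ by (9).

Suppose now that $Y\not\subset\pi_2^{-1}(Z)$. At a general point of $Y$ we have $\sigma\ne0$ and $\alpha(\sigma)=0$. By Lemma 3, $\beta|_Y$ vanishes on $\mathcal O(-P)|_Y$ generically, hence everywhere. It therefore factors through a map
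$$\mathcal O(P-H_1)|_Y=(\mathcal U_1/\mathcal O(-P))|_Y\longrightarrow\mathcal Q_2(-E)|_Y.$$
This map is nowhere zero, because $\beta$ is nowhere zero. So $\mathcal Q_2(H_1-P-E)|_Y$ has a nowhere vanishing section, and its second Chern class is zero. ∎

**Lemma 7.** *If $Y\not\subset Z(\tau)$, then $\Omega\cdot Y\ge-2b\,e_Y$. If $\Sigma$ is a plane, there is no such $Y$.*

*Proof.* If $\Sigma$ is a plane, it contains $\lambda(w)$ for general $w$, hence for every $w\in W^\circ$. Since $o\notin\Sigma$, (7) shows that $\Theta\cap W^\circ$ is empty. This proves the second assertion.

For the first, (G2) gives $Y\not\subset W_0$. A general point of $Y$ is therefore a pair of points of $\widetilde S\setminus\mathcal C$ with the same image under $\bar f$. As $\bar f$ is quasi-finite outside $\mathcal C$, both projections of $Y$ are generically finite.

Take a resolution of $Y$ on which the second projection lifts to $\widetilde S$. The two maps to $\widetilde S$ have the same composite with $\bar f$, so they pull $P$ back to the same class. Since $P^2=n>0$, they have the same degree $e_Y$. The projection formula now gives
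$$\mathrm{pt}_2\cdot Y=e_Y,\qquad H_2P\cdot Y=H_2M_2\cdot Y=m\,e_Y,\qquad (H_1-P)^2\cdot Y=(a-m)e_Y.\tag{10}$$

We rewrite (9) as
$$\begin{aligned}\Omega\equiv{}&(M_2-E)(H_1+2H_2-E)+H_1L_2+E(2P+M_1)\\&+\big[a\,\mathrm{pt}_2+(H_1-P)^2-H_2P-2H_2M_2\big].\end{aligned}$$
Each of the three terms in the first line is nonnegative on $Y$:

- Since $\bar\tau|_Y=0$ and $\tau|_Y\ne0$, the section $\tau|_Y$ is a nonzero section of the subbundle $\mathcal O(M_2-E)|_Y$. The class $H_1+2H_2-E$ is nef by (5).
- The divisor $L$ is big, because $L^2=l-m+M^2\ge n>0$ and $LH>0$. Hence $L_2|_Y$ is big, while $H_1$ is nef.
- The surface $Y$ is not contained in $E$, and $2P+M_1$ is nef.

By (10) and (3), the bracket has degree
$$(2a-4m)e_Y=\big(2(l-m)-2b\big)e_Y\ge-2b\,e_Y$$
on $Y$. ∎

*Proof of Proposition 2.* Sum Lemmas 6 and 7 over the components of the effective cycle $\Xi$, with their multiplicities. This gives
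$$\Omega\cdot\Xi\ge-2b\,(\mathrm{pt}_1\cdot\Xi)=-2b(n-1).$$
If $\Sigma$ is a plane, it gives $\Omega\cdot\Xi=0$. Now apply Lemma 5. ∎

## 5. Proof of the Theorem

**Proposition 8.** *If $n>0$, then $l=m$ and $S$ is a Veronese surface of bidegree $(3,1)$.*

*Proof.* Put $h=0$ if $\Sigma$ is a plane, and $h=\lfloor(m-1)^2/4\rfloor$ otherwise. The integers $b$ and $n-1$ have sum $m-1$, so their product is at most $\lfloor(m-1)^2/4\rfloor$. In both cases Proposition 2 gives
$$L(L+K)\ge l(l-3)-2h.\tag{11}$$

Let $C$ be a general hyperplane section of $S$. It is smooth, irreducible and disjoint from $Z$. A general hyperplane through a general point $s\in S$ avoids the other points of the finite set $f^{-1}(f(s))$. Hence $f$ maps $C$ birationally onto a curve of degree $m$.

If $\Sigma$ is not a plane, then $f(C)$ is not planar. Indeed, a plane containing $f(C)$ would give a nonzero section of $\mathcal O(M-H)$, whereas $(M-H)H=-l<0$. So (2), or the bound for plane curves when $\Sigma$ is a plane, yields
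$$H(H+K)\le m(m-3)-2h.\tag{12}$$

The subsystem of $|M|$ defined by $\varphi$ has no fixed component and maps $S$ onto a surface. By Bertini's theorem its general member is integral, so
$$M(M+K)\ge-2.\tag{13}$$

Substitute (11), (12) and (13) into the identity
$$H(H+K)=L(L+K)+M(M+K)+2LM.$$
The terms $2h$ cancel, leaving
$$(l-m)(d-3)+2LM\le2.\tag{14}$$

By (3) and the Hodge index theorem,
$$1\le n\le M^2\le m^2/d\le m/2.$$
Thus $m\ge2$, $d\ge4$ and $LM=m-M^2\ge m/2\ge1$. Inequality (14) now forces $l=m=2$ and $M^2=n=1$. By (3), $Z=\emptyset$ and $(a,b)=(3,1)$.

So $f$ is a birational morphism from $S$ onto a plane. Equality holds in the Hodge index inequality, so $H\equiv2M$. Hence $f$ is finite, and therefore an isomorphism onto that plane. We conclude that $(S,H)\cong(\mathbb P^2,\mathcal O(2))$. ∎

*Proof of the Theorem.* By Propositions 1 and 8, every saturated invertible subsheaf $\mathcal O(-M)\subset\mathcal U$ with $MH\le d/2$ satisfies $MH=d/2$. Thus $\mathcal U$ is semistable. The same propositions show that it is stable unless $S$ is on the list.

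Conversely, let $\pi:S\to B$ be a scroll with $a=b$. Each ruling is a line in $G$, on which $\mathcal U$ restricts to $\mathcal O\oplus\mathcal O(-1)$. Hence $\pi^*\pi_*\mathcal U$ is a line subbundle $\mathcal O(-M)\subset\mathcal U$ with $M^2=0$. The equality $c_2(\mathcal U(M))=0$ gives $MH=b=d/2$, so $\mathcal U$ is not stable.

On a Veronese surface of bidegree $(3,1)$, the bundle $\mathcal E=\mathcal U\otimes\mathcal O_{\mathbb P^2}(1)$ has $c_1=c_2=0$, so $\chi(\mathcal E)=2$. It is self-dual and contained in $V\otimes\mathcal O_{\mathbb P^2}(1)$, so $h^2(\mathcal E)=h^0(\mathcal E(-3))=0$. Thus $\mathcal E$ has a nonzero section, and $\mathcal U$ is not stable.

The assertions for $\mathcal Q$ follow by projective duality. ∎

*Proof of the Corollary.* Bogomolov's inequality [Bo] states that a semistable rank two bundle on a smooth complex projective surface satisfies $c_1^2\le4c_2$. Applied to $\mathcal U$ and $\mathcal Q$, it gives $a+b\le4b$ and $a+b\le4a$.

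An irreducible homogeneous bundle on $G$ restricts to $\operatorname{Sym}^i\mathcal U\otimes\operatorname{Sym}^j\mathcal Q\otimes\mathcal O(kH)$ for some $i,j\ge0$ and $k\in\mathbb Z$. In characteristic zero, tensor products of semistable bundles are semistable [HL, Theorem 3.1.4], and so are their direct summands. This proves the second assertion. ∎
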